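\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}{Fact}
\def\RR{\mathbb{R}}
\def\cR{\mathcal{R}}

\begin{document}

\title[The entropy of meshes in three-space]{The entropy of meshes in three-space, with applications to encoding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Encoding the connectivity of a triangulation of genus $g$ with $n$ triangles takes $2g\log g+O(n)$ bits, and for abstract triangulations this is optimal. We show that the leading term is halved if the surface is embedded in $\RR^3$ with flat triangles: $g\log g+O(n\log\log n)$ bits suffice, although the decoder is given no coordinates. The same principle governs all meshes in three-space, whether surfaces, solids or non-manifold complexes. A mesh with $n$ simplices can be encoded in $r\log r+o(n\log n)$ bits, where $r$ is the largest rank of a free quotient of its fundamental group. Both leading terms are optimal. In particular, among the $g^{(2+o(1))g}$ triangulations of genus $g$ and linear size, $g^{(1+o(1))g}$ are realizable as polyhedra.
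\end{abstract}

\maketitle

\section{Introduction}

A planar triangulation can be described with a constant number of bits per triangle. In higher genus the handles have to be described as well. The code of Castelli Aleardi, Fusy and Lewiner~\cite{CFL}, based on Schnyder woods, records for this purpose $2g$ special edges at a logarithmic cost each. When the genus is large these edges account for almost the whole code, and a counting argument shows that their cost is unavoidable.

That argument counts abstract triangulations. The objects of mesh compression, however, lie in three-space, with flat faces and no self-intersections. In this article we determine, to leading order, how much information the connectivity of such an object can carry.

A \emph{mesh} is a finite connected geometric simplicial complex in $\RR^3$. Its \emph{type} is its isomorphism class as an abstract complex. A \emph{polyhedral surface} is a mesh that is a closed surface; it is necessarily orientable. The \emph{corank} of a mesh $X$ is the largest $r$ such that $\pi_1(X)$ maps onto a free group of rank $r$. It is at most the first Betti number. A closed orientable surface of genus $g$ has first Betti number $2g$ but corank $g$. Logarithms are in base $2$, and all implied constants are absolute.

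\subsection{Related Work}

\subsubsection{Encoding triangulated surfaces}
Asymptotically optimal codes based on Schnyder woods are known on the sphere~\cite{PS} and on the torus~\cite{DGL}. In arbitrary genus, Edgebreaker~\cite{Lo} and the code of~\cite{CFL} use four bits per vertex and $O(g\log n)$ further bits. Budzinski and Louf~\cite{BL} count triangulations of linear genus, with loops and multiple edges allowed, up to a subexponential factor. None of these results uses an embedding in space.

\subsubsection{Realizing and counting meshes}
Every triangulated sphere is the type of a polyhedral surface, by Steinitz's theorem, and so is every triangulated torus~\cite{ABE}. Computer searches found triangulations of higher genus that are not~\cite{BG,Sc}; see~\cite{Zi} for background. Adiprasito and Benedetti~\cite{AB} prove that convex and star-shaped solid meshes have only exponentially many types. They also describe $g!$ abstract triangulations of genus $g$ made of tubes. The gap between roughly $g^g$ patterns of tubes and roughly $g^{2g}$ surfaces underlies the work of Guth, Parlier and Young~\cite{GPY} on pants decompositions.

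\subsubsection{Tools}
Counting geometric objects by sign vectors goes back to Goodman and Pollack~\cite{GP}, and is applied to embeddings of random complexes in~\cite{NP}. Francke and T\'oth~\cite{FT} showed that a fixed planar point set carries few plane graphs with short polygonal edges. Our Lemma~\ref{lem:pair} is a statement of this kind for many planes at once. The clusters below follow Frederickson~\cite{Fr}, and recording local changes without their total order is an idea of Sleator, Tarjan and Thurston~\cite{STT}. Lemma~\ref{lem:corank} extends the known fact that the corank bounds the cycle rank of a Reeb graph~\cite{Ge,Mi}.

\subsection{Contributions}
After recalling the abstract case in Section~\ref{sec:abstract} and setting up a sweep in Section~\ref{sec:sweep}, we give our code in Section~\ref{sec:code}. For a mesh with $n$ simplices and corank $r$ its length is
$$r\log r+O\big(n(\log n)^{4/5}\log\log n\big),$$
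and for a polyhedral surface of genus $g$ its length is $g\log g+O(n\log\log n)$. No assumption is made on vertex degrees, shapes of simplices or sizes of coordinates. For surfaces this improves on every code for abstract triangulations when $n$ lies between a large multiple of $g$ and $o(g\log g/\log\log g)$. In Section~\ref{sec:count} we show that the leading terms are optimal, and we deduce the proportion of triangulations of high genus that are realizable. The bounds concern the length of the code only; we make no claim on running time.

The idea is as follows. A straight edge is given by four real parameters, and these determine its position in every horizontal plane at once. We pay for the relative position of a sparse sample of edges. Since horizontal slices are planar, it is then cheap to say how the samples are connected within a slice. What remains is to say \emph{in which} slices the connections occur, and the cost of this is bounded by the corank.

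\section{Encoding abstract triangulations}\label{sec:abstract}

Triangulations are simplicial, connected, closed and orientable. We recall the known estimate against which our results are to be compared.

\begin{proposition}\label{prop:abstract}
There is a constant $c$ such that, for $g\geq1$ and $n\geq cg$, the number of triangulations of genus $g$ with at most $n$ triangles is $2^{2g\log g+O(n)}$.
\end{proposition}
\begin{proof}
The code of~\cite{CFL} consists of $O(n)$ bits and the positions of $2g$ special edges around a spanning tree. The corners holding their $4g$ extremities take $O(n)$ bits. The pairing of the extremities takes $\log (4g-1)!!=2g\log g+O(g)$ bits.

Conversely, there are $(4g-1)!!/(2g+1)$ rooted maps of genus $g$ with one vertex and one face~\cite{WL}. The second barycentric subdivision of such a map is a triangulation with $O(g)$ triangles, and the map is recovered from it with $O(g)$ bits.
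\end{proof}

\section{Sweeping a mesh}\label{sec:sweep}

\subsection{Reduction to bounded degree}

\begin{lemma}\label{lem:degree}
There is a constant $\Delta$ with the following property. For every mesh $X$ with $n$ simplices there is a $2$-dimensional mesh $X'$ with $O(n)$ simplices such that every vertex of $X'$ lies in at most $\Delta$ simplices, $\pi_1(X')\cong\pi_1(X)$, and the type of $X$ is determined by the type of $X'$ and $O(n)$ bits. If $X$ is a polyhedral surface, $X'$ can be chosen to be one too.
\end{lemma}
\begin{proof}
Surround each vertex $v$ by a very small tetrahedron $B_v$ in general position. Surround the remaining part of each edge $e=uv$ by a much thinner triangular prism $B_e$, whose ends lie inside faces of $B_u$ and $B_v$. Let $B$ be the union of these solids. Let $Y$ be the union of their boundaries and of the closures of the sets $\tau\setminus B$, for the triangles $\tau$ of $X$.

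Add to the $2$-skeleton of $X$ first the $B_v$ and then the $B_e$. Each step attaches a convex solid along a contractible polyhedron, so it preserves the homotopy type. The result is also obtained from $Y$ by attaching $3$-cells. Hence $\pi_1(Y)\cong\pi_1(X)$.

If $X$ is a polyhedral surface we define $Y$ differently. For each $v$, replace the disk $X\cap B_v$ by one of the two disks of $\partial B_v$ with the same boundary. This gives an embedded surface homeomorphic to $X$.

In both cases $Y$ is divided by $O(n)$ segments into flat polygonal regions, and each point lies on $O(1)$ segments and regions. Triangulate the regions without new vertices. The triangles at a vertex can be grouped into $O(1)$ fans, each contained in one region and of angle less than $\pi$. For a small $\delta$, put a new vertex on each edge at distance $\delta$ from each endpoint. Each triangle now consists of three tips and a convex hexagon. Triangulate the hexagons arbitrarily. The tips of a fan form a convex polygon, which we retriangulate in a zigzag. The resulting mesh $X'$ has bounded degree and $O(n)$ simplices.

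To recover $X$ in the first case, record for each triangle of $X'$ whether it lies on some $\partial B_v$, on the lateral surface of some $B_e$, or in a triangle of $X$. The connected components of these three parts correspond to the vertices, edges and triangles of $X$, and their contacts give the incidences. One more bit per lateral triangle tells whether it lies in a tetrahedron of $X$. That tetrahedron is then spanned by the two triangles of $X$ that bound the lateral strip. In the second case, mark the new disks and the edges of $X'$ lying on edges of $X$.
\end{proof}

From now until the proof of Theorem~\ref{thm:main}, $X$ is a $2$-dimensional mesh with $n$ simplices, each vertex lies in at most $\Delta$ simplices, and $n$ is large.

\subsection{Slices and clusters}

Rotate $X$ so that its vertices $v_1,\ldots,v_N$ have strictly increasing heights. For $0\leq t\leq N$, \emph{level} $t$ is a horizontal plane above $v_1,\ldots,v_t$ and below the other vertices. Its intersection with $X$ is a plane straight-line graph $L_t$, the \emph{slice}, of maximum degree at most $\Delta$. The \emph{nodes} of $L_t$ are identified with the edges of $X$ crossing level $t$, and its \emph{arcs} come from triangles. The slices $L_0$ and $L_N$ are empty.

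The passage from level $t-1$ to level $t$ is \emph{event} $t$. Let $W_t$ be the set of edges of the simplices containing $v_t$. Then $|W_t|=O(1)$, and:
\begin{equation}\label{eq:local}
\parbox{0.85\textwidth}{An edge outside $W_t$ is a node of both $L_{t-1}$ and $L_t$ or of neither. In the first case it has the same neighbors in both.}
\end{equation}

A \emph{cluster} $Q$ is a set of edges of $X$, with a birth event $b$ and a death event $d>b$. It is \emph{alive} at the levels $b,\ldots,d-1$. We also fix a nonempty set $S$ of edges, the \emph{samples}. A cluster is \emph{bare} if it contains no sample.

Event $t$ \emph{involves} the clusters that are born or die at $t$, and the clusters adjacent to one of these in $L_{t-1}$ or $L_t$. Let $S_t$ be the set of samples in the clusters involved in event $t$. The event is \emph{bare} if $S_t=\emptyset$, and \emph{sampled} otherwise. Two distinct samples are \emph{close} at level $t$ if they lie in the same cluster or in adjacent clusters of $L_t$.

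\begin{definition}
A $(\kappa,\mu)$-clustering, with $\kappa,\mu\geq2$, is a family of clusters and a set of samples satisfying the following conditions.
\begin{itemize}
\item[(C1)] The clusters alive at level $t$ partition the nodes of $L_t$ into connected sets of size at most $\kappa$.
\item[(C2)] At event $t$, $O(1)$ clusters are born or die. A cluster alive at both levels $t-1$ and $t$ avoids $W_t$. Every component of the subgraph of $L_t$ induced by the clusters born at $t$ meets $W_t$.
\item[(C3)] A bare cluster is a whole component of each slice in which it is alive.
\item[(C4)] Each $S_t$ has at most $\mu$ elements. At each level, a sample is close to at most $\mu$ others.
\end{itemize}
\end{definition}

By (C2) there are $O(n)$ clusters. By (C3) a bare cluster is involved only in its birth and its death.

\begin{lemma}\label{lem:cluster}
\emph{(a)} For each integer $2\leq k\leq n$ there is a clustering with $\kappa=O(k)$, $\mu=O(k^2)$ and $|S|=O(n\log k/k)$.

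\emph{(b)} If $X$ is a polyhedral surface, there is a clustering with $\kappa=O(\log^2n)$, $\mu=O(1)$ and $|S|=O(n/\log n)$.
\end{lemma}
\begin{proof}
(a) A tree of maximum degree at most $\Delta$ with more than $\Delta k$ nodes has an edge with at least $k$ nodes on each side: take the edge from a centroid to its largest branch. So any connected set of at least $k$ nodes of a slice can be partitioned into connected sets of sizes between $k$ and $\Delta k$. We maintain that every cluster has at most $\Delta k$ nodes, and either has at least $k$ nodes or is a whole component.

At event $t$, kill the clusters that meet $W_t$. Let $U$ be the set of nodes of $L_t$ outside the remaining clusters. By~\eqref{eq:local}, every component of $L_t[U]$ meets $W_t$, so there are $O(1)$ components. For each component that has fewer than $k$ nodes and has a neighbor outside $U$, kill one cluster containing such a neighbor and add its nodes to $U$. By~\eqref{eq:local} this cluster was not a whole component of $L_{t-1}$, so it has at least $k$ nodes. Now $|U|=O(k)$, and each component of $L_t[U]$ has at least $k$ nodes or is a component of $L_t$. Partition these components into $O(1)$ new clusters as above. This gives (C1) and (C2).

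Put each edge in $S$ independently with probability $(\ln k)/k$. Then add one edge from each cluster of size at least $k$ that was missed. Such a cluster is missed with probability at most $1/k$, so the expected size of $S$ is $O(n\log k/k)$. Fix an outcome no larger than the expectation, and add an edge if it is empty. Then (C3) holds. A cluster is adjacent to $O(k)$ clusters in a slice, which gives (C4).

(b) Each slice is a disjoint union of cycles, oriented as the boundary of the part of $X$ below it. Let $\kappa=\lceil3\log^2n\rceil$, and put each edge in $S$ independently with probability $1/\log n$. There are at most $n^2$ directed paths with $\kappa$ nodes in all the slices, and each is missed with probability at most $n^{-3}$. So we can choose $S$ nonempty, of size $O(n/\log n)$, and meeting all these paths.

Partition each slice by cutting its cycles just before each sample. By~\eqref{eq:local}, a part of $L_{t-1}$ or $L_t$ that avoids $W_t$ is a part of both, and we treat it as the same cluster. All other parts die or are born at $t$. A cluster has at most one sample and at most two neighboring clusters in a slice. Hence (C1)--(C4) hold.
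\end{proof}

\subsection{The history of a clustering}

The \emph{history} is the directed multigraph with a vertex for each event and, for each cluster, an edge from its birth to its death. We consider it up to isomorphism, so the order of the events is forgotten. It is connected, because each edge of $X$ yields a path between the events of its endpoints.

\begin{lemma}\label{lem:history}
The type of $X$ is determined by the history and $O(n\kappa\log\kappa)$ bits. For the clustering of Lemma~\ref{lem:cluster}(b), $O(n\log\kappa)$ bits suffice.
\end{lemma}
\begin{proof}
Number the nodes within each cluster. For each event $t$, record the partial bijection between the nodes of the dying clusters and those of the newborn clusters that identifies equal edges of $X$. An edge of $X$ is then a maximal chain of identified nodes, and the chain begins and ends at the events of its endpoints. Record also the $O(1)$ pairs of edges starting at $v_t$ that span a triangle. This determines $X$, with $O(\kappa\log\kappa)$ bits per event.

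In case (b), number the nodes along the cycles. By~\eqref{eq:local} the bijection then consists of $O(1)$ runs of consecutive numbers, so it takes $O(\log\kappa)$ bits.
\end{proof}

\section{Encoding meshes of arbitrary topology}\label{sec:code}

\begin{theorem}\label{thm:main}
The type of a mesh with at most $n$ simplices and corank $r$ can be encoded in
$$r\log r+O\big(n(\log n)^{4/5}\log\log n\big)$$
bits. The type of a polyhedral surface of genus $g$ with at most $n$ triangles can be encoded in $g\log g+O(n\log\log n)$ bits.
\end{theorem}

Here $0\log0=0$. By Lemma~\ref{lem:history} our task is to encode the history, and we do so in three steps. Lemma~\ref{lem:corank} contains the topology and Lemma~\ref{lem:pair} the geometry. The code itself is analyzed in Lemma~\ref{lem:code}. Throughout, $r$ is the corank of $X$, and we fix a clustering with $\kappa,\mu=O(\log^2n)$.

\subsection{Links, holes and the corank}

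If two samples are close at exactly one of the levels $t-1$ and $t$, then both belong to $S_t$. Indeed, at the level where they are close, one of their clusters dies or is born at $t$, and the other is equal or adjacent to it.

Let $e,f$ be distinct samples. Let $t<t'$ be consecutive among the events $u$ with $e,f\in S_u$. Then $e$ and $f$ are close at all the levels $t,\ldots,t'-1$ or at none of them. In the first case we call $(\{e,f\},t,t')$ a \emph{link}, with \emph{ends} $t$ and $t'$. Whenever two samples are close at a level, exactly one link between them covers that level. There are at most $\mu^2n$ links.

Call two events $t,t'$ adjacent if $S_t\cap S_{t'}\neq\emptyset$. Let $R$ be a nonempty set of sampled events that is connected for this relation, and put $S_R=\bigcup_{t\in R}S_t$. A \emph{boundary link} of $R$ is a link with exactly one end in $R$. The boundary links form a graph on the vertex set $S_R$. Its components are the \emph{holes} of $R$, and $h(R)$ is their number. Finally, let
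$$\gamma=\#\{\text{bare clusters}\}-\#\{\text{bare events}\}.$$

\begin{lemma}[Corank inequality]\label{lem:corank}
For every partition $\cR$ of the sampled events into connected sets,
$$\gamma+\sum_{R\in\cR}\big(h(R)-1\big)\leq r+|S|.$$
\end{lemma}
\begin{proof}
Let $F$ be the free group with a generator for each pair formed by a set $R\in\cR$ and a hole of $R$, and a generator $y_Q$ for each bare cluster $Q$. We construct a homomorphism $\pi_1(X)\to F$ with large image.

\emph{Labels of links.} For $t\in R$ and $e\in S_t$, let $x(e,t)$ be the generator of the hole of $R$ containing $e$. For a link between $e$ and $f$ with ends $t,t'$ we have
$$x(e,t)x(f,t)^{-1}=x(e,t')x(f,t')^{-1}.$$
This is clear if $t$ and $t'$ lie in the same set of $\cR$. Otherwise the link is a boundary link of both sets, and both sides equal $1$. For each level $u$ covered by the link, denote this element by $\omega_u(e,f)$. Put $\omega_u(e,e)=1$. Thus, if $e,f$ are equal or close at a level $u\in\{t-1,t\}$, then
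\begin{align}
\omega_u(e,f)&=x(e,t)x(f,t)^{-1}&&\text{if } e,f\in S_t,\label{eq:in}\\
\omega_{t-1}(e,f)&=\omega_t(e,f)&&\text{otherwise.}\label{eq:out}
\end{align}

\emph{Labels of edges.} Choose a sample $s(Q)$ in each cluster $Q$ that is not bare. Cut $X$ along all the levels to obtain a cell complex $\widehat X$. Its vertices are the $v_t$ and the nodes of the slices. Give an arc of $L_u$, directed from a cluster $Q$ to a cluster $Q'$, the label $1$ if $Q=Q'$ and the label $\omega_u(s(Q),s(Q'))$ otherwise. The latter is defined by (C3).

Consider the closed slab between levels $t-1$ and $t$. Call one of its vertices \emph{active} if it is $v_t$ or a node whose cluster $Q$ is involved in event $t$. Define a potential $p$ on the active vertices of this slab by $p(v_t)=1$ and, for a node $a$ of $Q$,
$$p(a)=\begin{cases}x(s(Q),t)&\text{if $Q$ is not bare,}\\ 1&\text{if $Q$ is bare and is born at $t$,}\\ y_Q&\text{if $Q$ is bare and dies at $t$.}\end{cases}$$
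A non-horizontal edge of the slab has either two active endpoints or none, by (C2). When it is directed from $a$ to $b$, label it $p(a)p(b)^{-1}$ in the first case and $1$ in the second. By~\eqref{eq:in}, a horizontal edge with active endpoints $a,b$ also has the label $p(a)p(b)^{-1}$.

We claim that the product of the labels around each $2$-cell of the slab is $1$. If all its corners are active, the product telescopes. This covers the triangles of $X$ containing $v_t$. Otherwise the cell is a quadrilateral between two edges $e,e'$ of $X$, where the cluster $Q$ of $e$ is not involved. The cluster $Q'$ of $e'$ is equal or adjacent to $Q$, so it is neither born nor killed at $t$. Hence both non-horizontal sides have label $1$. The two horizontal sides have equal labels: this is trivial if $Q=Q'$, and otherwise it follows from~\eqref{eq:out}, since $s(Q)\notin S_t$. The claim follows, and the labels define a homomorphism $\pi_1(X)\to F$.

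\emph{The size of the image.} The image is a free group, so its rank is at most $r$. Let $V$ be the rational vector space whose basis is the set of generators of $F$. Let $V_0$ be the span of the abelianized image, so that $\dim V_0\leq r$. We now work in $V/V_0$, with additive notation. There is a function $\beta$ on the vertices of $\widehat X$ such that each edge from $a$ to $b$ has label $\beta(b)-\beta(a)$.

The active vertices of a slab induce a connected graph. Indeed, a node of $L_t$ in $W_t$ is an edge at $v_t$ or is adjacent to one. So by (C2) all newborn clusters are connected to $v_t$ through active vertices. A node of a dying cluster either ends at $v_t$ or continues into a newborn cluster. Every other involved cluster is adjacent to one of these. Therefore
\begin{equation}\label{eq:pot}
\beta(a)+p(a)=\beta(v_t)\qquad\text{for every active vertex $a$ of the slab.}
\end{equation}

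Let $e$ be a sample, crossing level $u$ at the node $a$ of a cluster $Q$. Put $c_u(e)=\beta(a)+\omega_u(s(Q),e)$. If $e\in S_t$ and $u\in\{t-1,t\}$, then~\eqref{eq:in} and~\eqref{eq:pot} give $c_u(e)=\beta(v_t)-x(e,t)$. If $e\notin S_t$ and $e$ crosses the slab, then $c_{t-1}(e)=c_t(e)$ by~\eqref{eq:out}. So $c_u(e)=c(e)$ does not depend on $u$, and
$$x(e,t)=\beta(v_t)-c(e)\qquad(e\in S_t).$$
If $t,t'\in R$ share a sample $e$, then $x(e,t)=x(e,t')$ and hence $\beta(v_t)=\beta(v_{t'})$. Thus $\beta(v_t)$ is constant on each $R\in\cR$. For a bare cluster $Q$ with birth $b$ and death $d$, the function $\beta$ is constant on the nodes of $Q$ at all its levels. So~\eqref{eq:pot} gives $y_Q=\beta(v_d)-\beta(v_b)$.

It follows that $V/V_0$ is spanned by the vectors $c(e)$, one vector for each $R\in\cR$, and one vector for each bare event. Hence
$$\sum_{R\in\cR}h(R)+\#\{\text{bare clusters}\}-r\leq|S|+|\cR|+\#\{\text{bare events}\},$$
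which is the stated inequality.
\end{proof}

\subsection{Encoding links in a slice}

We use two classical results. The first follows by iterating the planar separator theorem.

\begin{fact}[\cite{LT}]\label{fact:sep}
For every $\rho\geq1$, a planar graph with $m$ vertices and maximum degree at most $3$ has a set of $O(m/\sqrt\rho)$ edges whose removal leaves components with at most $\rho$ vertices.
\end{fact}

\begin{fact}[\cite{Wa,PR}]\label{fact:sign}
A list of $s$ real polynomials of degree at most $d$ in $\nu$ variables takes at most $(O(sd))^\nu$ sign vectors in $\{-,0,+\}^s$.
\end{fact}

Let $D=\lceil\log N\rceil$. The \emph{intervals} are $\{1,\ldots,2^D\}$, which has depth $0$, and the sets obtained from it by repeated halving. An interval of depth $j$ has $2^{D-j}$ elements. An interval \emph{cuts} a link if each of its halves contains one end. Each link is cut by exactly one interval, and its samples are close at the level between the two halves. We name the samples $1,\ldots,|S|$.

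\begin{lemma}[Pairing]\label{lem:pair}
For each interval $I$, let $\Lambda_I$ be a set of links cut by $I$, and let $E_I$ be the set of their samples. There is a header of $O(|S|\log n+\mu^2n)$ bits, and for each $I$ a word of $O(|\Lambda_I|\log\log n)$ bits, with the following property. Given the header and $E_I$, the word of $I$ is self-delimiting and determines the pairs of samples in $\Lambda_I$.
\end{lemma}
\begin{proof}
Let $\rho=\lceil(\kappa^2\mu\log n)^2\rceil$, so that $\log\rho=O(\log\log n)$. Fix $I$ and put $\ell=|\Lambda_I|$. Its word lists the partners of each element of $E_I$ in turn. If $\ell\leq\rho$, a partner is given by its rank in $E_I$, with $O(\log\rho)$ bits.

Suppose that $\ell>\rho$, and consider the slice between the halves of $I$. Join the two samples of each link of $\Lambda_I$ by a path within their clusters. Each path has at most $2\kappa$ nodes, and each node lies on at most $\kappa\mu$ paths. Enclose the union of the paths in a large triangle, and extend it to a straight-line triangulation of that triangle with $O(\kappa\ell)$ faces. Apply Fact~\ref{fact:sep} to the inner dual. Let $Z_I$ consist of the edges dual to the removed ones and the three outer edges. Then
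$$|Z_I|=O\Big(\frac{\ell}{\kappa\mu\log n}\Big),$$
and each face of the plane graph $Z_I$ contains at most $3\rho$ points of $E_I$. A path meets $Z_I$ only if it contains an endpoint of a segment of $Z_I$. This happens for $O(\ell/\log n)$ links, and for these we write the partner's name in full. For any other link, both samples lie in the same face of $Z_I$. We then write the partner's rank among the points of $E_I$ in that face, with $O(\log\rho)$ bits.

It remains to let the decoder know which samples lie in a common face of $Z_I$. The header first lists the intervals with $\ell>\rho$ and the numbers $|Z_I|$. The line of a sample has the form $\{(a+bz,\,a'+b'z,\,z):z\in\RR\}$. Take as variables these four coefficients for each sample and, for each listed interval, the height of its slice and the coordinates of the endpoints of the segments of $Z_I$. Since $\sum_I|\Lambda_I|\leq\mu^2n$, the number of variables is
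$$\nu=O(|S|+\mu^2n/\log n).$$

In the plane of each listed interval, consider the endpoints of $Z_I$ and the points of the sample lines. Form the coordinate differences of all pairs of these points and the orientation determinants of all triples. This gives $n^{O(1)}$ polynomials of degree at most $4$, and the decoder knows this list. By Fact~\ref{fact:sign}, their sign vector can be specified with $O(\nu\log n)$ bits. We put it in the header.

The signs determine the graph $Z_I$ and the sample points lying on it. By counting crossings with a vertical ray, they also determine which sample points are enclosed by each cycle of $Z_I$. Two points off a plane graph lie in the same face if and only if no cycle separates them. So the required partition is known.
\end{proof}

\subsection{The code and its length}

A \emph{block} of an interval $I$ is a maximal connected set of sampled events in $I$. Distinct blocks of $I$ have disjoint sets of samples. A link with both ends in $I$ has them in the same block, so a boundary link of a block has its other end outside $I$.

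A block is \emph{large} if it has more than $D$ events. It is \emph{visited} if its interval has depth $0$, or if it is contained in a large block of the parent interval. Large blocks are visited, and have depth less than $D$. A visited block that is not large is \emph{final}. The final blocks partition the sampled events.

A sample is \emph{split} in $I$ if it belongs to some $S_t$ for an event $t$ in each half of $I$. A sample that belongs to $m$ of the sets $S_t$ is split in $m-1$ intervals. So there are at most $\mu n$ splits in all.

We process the intervals by increasing depth. On reaching $I$, the decoder knows the set $A_I$ of samples of the visited blocks of $I$. It also knows the list $T_I$ of their boundary links, each given as a pair of samples. It therefore knows their holes, which are the components of the graph $(A_I,T_I)$. At depth $0$ we have $A_I=S$, and $T_I$ is empty. Nothing is written if $A_I$ is empty. Otherwise we do the following.

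\smallskip
\noindent\textsc{EncodeInterval}($I$)
\begin{enumerate}
\item Flag the holes that belong to final blocks. For each of them, one bit tells whether it is the first hole of its block. If it is not, $\lceil\log|A_I|\rceil$ bits name an earlier hole of that block.
\item For each final block $R$, write the sets $S_t$, $t\in R$, as subsets of $S_R$, in increasing order of $t$. The values of $t$ are not written. Discard the samples and boundary links of $R$.
\item Flag the remaining samples that are split in $I$.
\item Let $\Lambda_I$ be the set of links cut by $I$ whose ends lie in a large block. Their samples are split, so one bit per flagged sample gives $E_I$. Write the word of Lemma~\ref{lem:pair}.
\item Delete the split samples from the remaining graph. For each component that is left, one bit tells which half of $I$ contains the events of its samples. For each boundary link between two split samples, one bit tells which half contains its end.
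\end{enumerate}

Step 5 is well defined: the two samples of a boundary link share an event of $I$, so if neither is split they belong to the same half. After this step the decoder knows the half of each unsplit sample and of each boundary link. The split samples and the links of $\Lambda_I$ are passed to both halves. This gives $A_{I'}$ and $T_{I'}$ for each half $I'$.

\begin{lemma}[Length of the code]\label{lem:code}
The history can be encoded in
$$r\log n+O\big(|S|\log n+\mu^2n\log\log n\big)$$
bits.
\end{lemma}
\begin{proof}
We write the numerical parameters and the header of Lemma~\ref{lem:pair}, and run the procedure above.

\emph{Minor costs.} The flags of Steps 1 and 3 are placed in lists of total length at most $2\sum_I|A_I|\leq2(D+1)\mu n$. At most $2\mu n$ items are flagged. We concatenate these lists in the order of processing, and always write the distance to the next flag in a self-delimiting binary code. By concavity of the logarithm this takes $O(\mu n\log\log n)$ bits. In Step 2 we have $|S_R|\leq\mu D$, so this step also takes $O(\mu n\log\log n)$ bits in all. Step 4 takes $O(\mu^2n\log\log n)$ bits.

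\emph{The main cost.} At depth $j$ we have $|A_I|\leq\mu2^{D-j}$. So, apart from $O(\mu n\log\mu)$ bits in all, the rest of Step 1 spends $(h(R)-1)(D-j)$ bits on each final block $R$ of depth $j$.

A link of $T_I$ covers one of the two levels bounding $I$, so by (C4) a sample lies on at most $2\mu$ such links. Deleting a split sample therefore creates at most $2\mu$ components. So, apart from $O(\mu^2n)$ bits in all, Step 5 spends $h(R)$ bits on each large block $R$.

Let $\cR_j$ consist of the large blocks of depth $j$ and the final blocks of depth at most $j$. It is a partition of the sampled events into connected sets, and it has at most $N/D$ large blocks. By Lemma~\ref{lem:corank}, the two costs just isolated add up to at most
\begin{equation}\label{eq:main}
\sum_{j=0}^{D-1}\Big(\frac ND+\sum_{R\in\cR_j}\big(h(R)-1\big)\Big)\leq N+D\,(r+|S|-\gamma).
\end{equation}

\emph{Clusters with samples.} The decoder now has a list of the sampled events with their sets $S_t$. It also knows the order of the events containing a given sample. Indeed, this order is given within each final block, and distinct final blocks sharing a sample belong to disjoint intervals. At each sampled event we write $s(Q)\in S_t$ for each cluster $Q$ that is not bare and is born or dies there. This takes $O(n\log\mu)$ bits. Clusters with the same $s(Q)$ have disjoint lifetimes, so the $i$-th birth recorded for a sample matches its $i$-th death. This recovers these edges of the history.

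\emph{Bare clusters.} For each sampled event, write the numbers of bare clusters born and dying there. Then repeatedly take the first unmatched end of a bare cluster at a known event. One bit tells whether its other end is at a bare event not seen so far. If so, $O(1)$ bits describe that event and the end. If not, $\log n+O(1)$ bits name the other end among the known ones. The history is connected, so every bare event is discovered, and the second case occurs exactly $\gamma$ times. In particular $\gamma\geq0$, and the cost is $\gamma\log n+O(n)$.

The history is now known. Since $D\leq\log n+1$ and $\gamma\leq r+|S|=O(n)$, this last cost and~\eqref{eq:main} add up to at most $(r+|S|)\log n+O(n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:degree}, which preserves the corank and multiplies the size by at most a constant. Take the clustering of Lemma~\ref{lem:cluster}(a) with $k=\lceil(\log n)^{1/5}\rceil$. Both $|S|\log n$ and $\mu^2n\log\log n$ are then $O(n(\log n)^{4/5}\log\log n)$, and so is the cost of Lemma~\ref{lem:history}. Since $r\log n\leq r\log r+O(n)$, Lemma~\ref{lem:code} gives the first bound.

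For a polyhedral surface we have $r=g$. With the clustering of Lemma~\ref{lem:cluster}(b), all the error terms are $O(n\log\log n)$.
\end{proof}

\section{Application to counting and realizability}\label{sec:count}

\begin{proposition}\label{prop:lower}
For $r\geq3$ there are at least $2^{r\log r-O(r)}$ types of polyhedral surfaces of genus $r$ with $O(r)$ triangles. The same holds for solid meshes of corank $r$ with $O(r)$ tetrahedra. Hence the leading terms of Theorem~\ref{thm:main} are optimal.
\end{proposition}
\begin{proof}
Take a rooted cycle of length $2r-2$ and one of the $(2r-3)!!$ perfect matchings of its vertices. Join each matched pair by a path of length two. Draw this graph in $\RR^3$ with straight edges in general position, and form the solids $B_v$ and $B_e$ of Lemma~\ref{lem:degree}. Their union is a handlebody of genus $r$. Triangulate the boundaries of the solids compatibly, with $O(r)$ triangles, and cone each solid from an interior point. We obtain a solid mesh whose fundamental group is free of rank $r$, bounded by a polyhedral surface of genus $r$.

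From the type of either mesh, the matching is recovered with $O(r)$ bits: mark the parts coming from the $B_v$, the parts coming from the cycle, and the root. Since $(2r-3)!!=2^{r\log r-O(r)}$, the claim follows.
\end{proof}

Combining this with Theorem~\ref{thm:main} and Proposition~\ref{prop:abstract}, we obtain the following.

\begin{corollary}
There is a constant $c$ such that, if $g\to\infty$ and $cg\leq n=o(g\log g/\log\log g)$, then the polyhedral surfaces of genus $g$ with at most $n$ triangles have $g^{(1+o(1))g}$ types. These form a proportion $g^{-(1+o(1))g}$ of all triangulations of genus $g$ with at most $n$ triangles.
\end{corollary}

Thus thickened graphs already account for the leading order of the entropy of polyhedral surfaces. At the other end of the scale, Theorem~\ref{thm:main} gives a bound that needs neither convexity nor a manifold structure.

\begin{corollary}
The meshes with at most $n$ simplices and corank $o(n)$ have $n^{o(n)}$ types. This applies in particular to all simply connected meshes.
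\end{corollary}

\section{Conclusion and perspectives}

We have shown that the information in the connectivity of a mesh in $\RR^3$ is governed, to leading order, by the corank of its fundamental group. For surfaces, a handle costs $\log g$ bits instead of $2\log g$. Two questions are not settled by this work.

\subsubsection*{The error term}
Our error terms are superlinear, so for surfaces of small genus the classical codes remain shorter. We do not know whether $r\log r+O(n)$ bits always suffice.

\subsubsection*{Efficient coding}
The encoder never has to compute the corank, which enters only in the analysis. However, the header of Lemma~\ref{lem:pair} is an index in a very long list of sign vectors. It would be useful to reach the same length with a fast decoder, and to support navigation queries on the code.

\end{document}
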